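\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Note}[Theorem]{Note}
\def\R{\mathbb R}
\def\om{\omega}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}
\def\pq{\preccurlyeq}
\def\f{\varphi}
\def\eps{\varepsilon}
\def\s{\mathfrak s}
\def\Y{\mathcal Y}
\def\I{\mathcal I}
\def\J{\mathcal J}
\def\A{\mathcal A}
\def\E{\mathcal E}
\def\cP{\mathcal P}

\title{The harmonic spectrum of hydrogen in a strong laser pulse: plateau, cutoff and yield}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the radiation emitted by a hydrogen atom in a smooth laser pulse. The atom is described by the equation $i\psi_t=(-\frac12\Delta-|x|^{-1}-Fe(\om t)\cdot x)\psi$ in $\R^3$, and $\om\to0$. For every pulse shape and polarization we prove that the spectrum is $O(\om^\infty)$ above the largest energy with which a classical electron can return to the nucleus. A similar bound holds for the emitted electrons. In the tunnelling regime $F=\nu/\log(1/\om)$ we prove that the spectrum has a plateau of polynomial size. For the dominant returning orbits we obtain the yield, with its exact constant, as a product of ionization, propagation and recombination factors. For a class of flat-top pulses this establishes the cutoff law $3.17\,U_p$ from both sides. The Coulomb singularity, the Coulomb tail and all multiple scatterings are retained.
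\end{abstract}

\section{Introduction}

An atom in an intense infrared field of amplitude $F$ and frequency $\om$ radiates at very high multiples of $\om$. The spectrum has a long plateau \cite{Fe}, which ends near $I_p+3.17\,U_p$. Here $I_p$ is the ionization energy and $U_p=F^2/4\om^2$ \cite{KSK}. This effect is the basis of attosecond physics. It is explained by the three-step model \cite{Co,SYDK}: the electron tunnels out, moves classically in the field, and recombines when it is driven back to the nucleus. Electrons that rescatter instead reach energies up to $10\,U_p$ \cite{PBNW}.

The quantum version of the model \cite{Le} uses the strong field approximation, which drops the Coulomb force on the ionized electron. Its refinements predict that the yield is a product of three factors \cite{IBB,FMSS}. These derivations come without error bounds. The difficulty is that the plateau is exponentially small in $1/F$, and so is much smaller than many of the terms neglected.

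Rigorous work has dealt with other questions. It covers resonances in weak oscillating fields \cite{Ya}, the tunnelling rate in a static field \cite{HS}, and complete ionization, both for a $\delta$ well in a dipole field \cite{CLS} and for hydrogen with a localized forcing \cite{CLT}. Costin, Costin and Lebowitz \cite{CCL} solved a one dimensional model for all amplitudes, including the energy distribution of its electrons. They proposed it as a step towards realistic systems and towards universal features of emission. The cutoffs are such features. We know of no previous proof of the plateau or of the cutoff for an atom.

In atomic units the equation is
\begin{equation}\label{eq}
i\partial_t\psi=H(t)\psi,\qquad H(t)=H_0-Fe(\om t)\cdot x,\qquad H_0=-\tfrac12\Delta+V(x),\quad x\in\R^3 .
\end{equation}
The pulse shape $e\in C_c^\infty((\tau_-,\tau_+);\R^3)$ is fixed. The potential is real and satisfies
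\begin{equation}\label{V}
|\partial^\alpha V(x)|\le C_\alpha|x|^{-1-|\alpha|}\qquad(x\ne0).
\end{equation}
Before the pulse $\psi=e^{-iE_0t}\f_0$, where $\f_0$ is a normalized eigenfunction of $H_0$ with $E_0<0$. For hydrogen $V=-1/|x|$, $\f_0=\pi^{-1/2}e^{-|x|}$ and $E_0=-\frac12$. A gauge transformation gives a Hamiltonian with constant domain $H^2$. The energy estimate then bounds the propagator on $H^1$ by a fixed power of $1/\om$, for times $O(1/\om)$.

The acceleration of the electron is $Fe(\om t)-d(t)$, where
$$d(t)=\la\psi(t),\nabla V\,\psi(t)\ra .$$
Put $P=F/\om$, so that $P^2=4U_p$. The radiation emitted in a time window $\chi\in C_c^\infty(\R)$ and a frequency band $P^2\I$ is measured by
\begin{equation}\label{yield}
\Y(\chi,\I)=\int_{P^2\I}\Big|\int\chi(\om t)\,d(t)\,e^{i\Omega t}dt\Big|^2d\Omega .
\end{equation}

\subsection{The classical orbits}
An \emph{orbit} is a solution of $\ddot x=e(\tau)$, where $\tau=\om t$ and velocities are in units of $P$. An orbit that is at the origin at both times $\sigma<\tau$ has, at time $\tau$, the velocity
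$$v(\sigma,\tau)=\frac1{\tau-\sigma}\int_\sigma^\tau(u-\sigma)e(u)\,du .$$
Define
$$K_{\tau_1}(\tau)=\sup_{\tau_1\le\sigma<\tau}\tfrac12|v(\sigma,\tau)|^2,\qquad K=K_{\tau_-},\qquad
K^{\rm el}=\max_{\tau_-\le\tau\le\tau_+}\tfrac12\Big(\sqrt{2K(\tau)}+\Big|\int_\tau^\infty e\,\Big|\Big)^2 ,$$
with $K_{\tau_1}(\tau)=0$ for $\tau\le\tau_1$. The launch velocity is not restricted, so these bounds allow for any number of earlier collisions. For a sinusoidal field they lead to the constants
\begin{equation}\label{const}
v_*^2=\max_{l>0}\Big(1-\frac{\sin2l}{l}+\frac{\sin^2l}{l^2}\Big),\qquad
w_*^2=\max_{l>0}\Big(4-\frac{\sin 2l\cdot2}{l}+\frac{\sin^2l}{l^2}\Big).
\end{equation}
Numerically $2v_*^2=3.173\ldots$ and $2w_*^2=10.007\ldots$

\section{Main results}
\subsection{Results for general $V$, $F$ and polarization}

\begin{Theorem}\label{T1}
Assume \eqref{V}, and let $\om\to0$ with $\om^{1/2}\le F\le1$.

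(i) If $\eta_1>\max_{\operatorname{supp}\chi}K$, then $\Y(\chi,[\eta_1,\infty))=O(\om^\infty)$.

(ii) If $\eta_1>K^{\rm el}$, then $\|\mathbf 1_{[\eta_1P^2,\infty)}(H_0)\,\psi(\tau_+/\om)\|=O(\om^\infty)$.
\end{Theorem}

\subsection{The plateau: results for hydrogen in the tunnelling regime}
Now let the atom be hydrogen in its ground state, and let the field point along the $z$ axis. We regard $e$ as a scalar and write $f(t)=Fe(\om t)$. The orbit born at rest at the origin at time $\sigma$ is
$$\beta(\sigma,\tau)=\int_\sigma^\tau(\tau-u)e(u)\,du .$$

\begin{Definition}
A pair $\sigma_0<\tau_0$ with $\beta(\sigma_0,\tau_0)=0$ is a \emph{dominant return} if
\begin{itemize}
\item $v_0:=\int_{\sigma_0}^{\tau_0}e\ne0$ and $e_0:=|e(\sigma_0)|>\frac12e_{\max}$, where $e_{\max}=\max|e|$;
\item $\beta$ has no other zero with $\sigma<\tau\le\tau_0$ and $|e(\sigma)|\ge e_0$.
\end{itemize}
\end{Definition}

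For $\om t$ near $\tau_0$, let $s=s(t)$ be the birth time, defined by $\beta(\om s,\om t)=0$ with $\om s$ near $\sigma_0$. Let $k(t)=\int_{s(t)}^tf$ be the return momentum.

\begin{Theorem}\label{T2}
Let $(\sigma_0,\tau_0)$ be a dominant return. There is $\nu_0>0$ such that the following holds for $0<\nu<\nu_0$ and $F=\nu/\log(1/\om)$. There are arbitrarily small open intervals $\J\ni\tau_0$ and $\I\ni\frac12v_0^2$ such that, for every real nonzero $\chi\in C_c^\infty(\J)$, as $\om\to0$,
\begin{equation}\label{formula}
\Y(\chi,\I)=2\pi(1+o(1))\int\chi(\om t)^2\;
\underbrace{\frac{4e^{-2/(3|f(s)|)}}{|f(s)|}}_{\rm ionization}\;
\underbrace{\frac1{\pi f(s)^2(t-s)^3}}_{\rm propagation}\;
\underbrace{\frac{16\pi}{k(t)^2}}_{\rm recombination}\,dt .
\end{equation}
\end{Theorem}

In this regime $e^{-1/F}=\om^{1/\nu}$. The yield \eqref{formula} is therefore of polynomial size in $\om$, while the yield beyond the cutoff is smaller than every power.

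\begin{Corollary}\label{C}
Let $e=-(\E\cos\tau)''$, where the envelope $\E\in C_c^\infty$ satisfies $0\le\E\le1$ and equals $1$ on $[-\pi/2,3\pi]$. Assume $|e|\le1$ everywhere and $|e|\le0.94$ for $\tau\le-\pi/2$. (Such envelopes exist.) Let $\chi\in C_c^\infty((-\pi/2,3\pi))$ equal $1$ on $[\pi,2\pi]$, and let $F=\nu/\log(1/\om)$.

(i) The yield at frequencies above $(2v_*^2+\eps)U_p$ is $O(\om^\infty)$ for every $\eps>0$.

(ii) If an open interval $\I$ meets $(0,v_*^2/2]$, then $\Y(\chi,\I)\ge\om^{5+1/\nu}$ for $\nu<\nu_0(\I)$ and small $\om$. Thus the plateau fills the whole range up to $2v_*^2U_p=3.173\ldots U_p$.

(iii) The probability of a final electron energy above $(2(w_*+2\|\E'\|_\infty)^2+\eps)U_p$ is $O(\om^\infty)$.
\end{Corollary}

\begin{Note}
The term $I_p$ in the empirical law is $o(U_p)$ here, and we do not resolve it. For the electrons we prove only the upper bound. Theorem \ref{T2} does not cover returns that are preceded by the return of an orbit born in an equal or stronger field, as happens in the later cycles of a long pulse. Theorem \ref{T1} has no such restriction.
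\end{Note}

\section{Proofs}
\subsection{Organization of the paper and main ideas}
In \S\ref{S2} we rescale \eqref{eq} to a semiclassical equation in space-time. Scattering at the nucleus changes momentum but preserves time and energy, and at high energy it is weak. This gives a propagation estimate through the nucleus, and Theorem \ref{T1} follows in \S\ref{S3}. For related results on singular potentials see \cite{BW,CJK,GW,Hi}.

For Theorem \ref{T2} we subtract an adiabatic state, accurate to high order as in \cite{Ne}, which is confined by a wall at the tunnel exit (\S\ref{S4}). The remainder is generated by a source on that wall. It is already of tunnelling size, so relative errors suffice from then on. A splitting of this kind is used heuristically in \cite{TS}. We compute the strength of the source from the transverse integral of the wave function (\S\ref{S5}), a device we take from \cite{MLI}. We then follow the emitted packets to the nucleus and past it (\S\ref{S6}, \S\ref{S7}). The estimate of \S\ref{S2} controls what the singularity does to them (\S\ref{S8}). Corollary \ref{C} is proved in the Appendix.

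Throughout, $\chi_r(x)$ is a smooth cutoff equal to $1$ for $|x|\le r/2$ and to $0$ for $|x|\ge r$.

\subsection{Propagation through the nucleus}\label{S2}
In this subsection and the next, $t$ and $x$ denote the scaled variables $\om t$ and $\om^2x/F$. With $h=\om^3/F^2$ and $\gamma=\om/F$, equation \eqref{eq} becomes $\cP\psi=0$, where
$$\cP=\cP_0+V_h,\qquad \cP_0=-ih\partial_t-\tfrac12h^2\Delta-e(t)\cdot x,\qquad|\partial^\alpha V_h|\le C_\alpha h\gamma|x|^{-1-|\alpha|}.$$
We have $\om^3\le h\le\om^2$ and $\gamma\le h^{1/6}$. The size $h/\gamma$ of the atom is at most $h^{1/2}$.

Let $\eta$ be the symbol of $ih\partial_t$. The characteristic set of $\cP_0$ is $\eta=\frac12|\xi|^2-e\cdot x$, and its bicharacteristics are the orbits. On $x\ne0$ the term $V_h$ is smooth and of lower order. There we use two standard facts \cite[Appendix E]{DZ}, valid for $w$ polynomially bounded in $h$ with $\cP w=O(h^\infty)$.
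\begin{itemize}
\item Off the characteristic set $w=O(h^\infty)$ microlocally. This includes large $\xi$ when $\eta$ is bounded.
\item If $w=O(h^N)$ microlocally at one end of a compact piece of orbit, the same holds at the other end.
\end{itemize}
All the estimates below are uniform for $e$ in a compact subset of $C^\infty$.

A \emph{cutoff at} $(t_0,\eta_0)$ is a properly supported operator $M=M(t,ih\partial_t)$ whose symbol is in $C_c^\infty(\R^2)$ and equals $1$ near that point. It commutes with $V_h$. If $\cP w=\s$, then $(-\frac12h^2\Delta+V_h)Mw$ is locally bounded by $w$ and $\s$. Hence
\begin{equation}\label{ell}
\|\chi_rMw\|_{L^2_tH^1_x}\ls h^{-C}(\|w\|_{L^2_{\rm loc}}+\|\s\|_{L^2_{\rm loc}}).
\end{equation}

Let $\Omega_0=\{|x|\le h\}$ and $\Omega_j=\{2^{j-1}h<|x|\le2^jh\}$. Following \cite{AH}, put
$$\|\s\|_B=\sum_j(2^jh)^{1/2}\|\s\|_{L^2(\R\times\Omega_j)},\qquad
\|w\|_{B^*}=\sup_j(2^jh)^{-1/2}\|(w,h\nabla w)\|_{L^2(\R\times\Omega_j)} .$$
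Let $z$ be any Cartesian coordinate of $x$. By the Cauchy--Schwarz inequality, and Hardy's inequality on $\Omega_0$,
\begin{gather}
\|\s\|_{L^1_zL^2}+h^{1/2}\|\s\|_{L^2}\ls\|\s\|_B,\qquad
\|\chi_rV_hw\|_B\ls h\gamma\log(1/h)\,\|\chi_rw\|_{B^*},\label{n1}\\
\|w\|_{B^*}\ls\min\big(\|(w,h\nabla w)\|_{L^\infty_zL^2},\ h^{-1/2}\|(w,h\nabla w)\|_{L^2}\big).\label{n2}
\end{gather}

\begin{Proposition}\label{P}
Let $w$ and $\s$ be polynomially bounded in $L^2$ on bounded time intervals. Suppose $\cP w=\s$, $w=0$ for $t<\tau_1$, and $\s=O(h^\infty)$ away from $x=0$.

(i) Every point of the wave front set $WF(w)$ with $x\neq0$ lies on an orbit that was at $x=0$ at an earlier time $\ge\tau_1$.

(ii) Let $\eta_0\notin[0,K_{\tau_1}(t_0)]$. For every $N$ and every cutoff $M$ at $(t_0,\eta_0)$ there are $r>0$ and a cutoff $M_1$ at the same point such that
$$\|\chi_rM_1w\|_{B^*}\ls h^{-1}\|\chi_1M\s\|_B+h^N .$$
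\end{Proposition}

\begin{proof}
(i) Otherwise the point could be propagated back to a time when $w=0$.

(ii) Put $g=\s-V_hw$, so that $\cP_0w=g$. We claim that for every $M$ and $r$ there are $M_1$ and $r_1$ with
\begin{equation}\label{step}
\|\chi_{r_1}M_1w\|_{B^*}\ls h^{-1}\|\chi_rMg\|_B+O(h^\infty).
\end{equation}

Let $m=(t_0,\eta_0,0,\xi_0)$ be a characteristic point; there are none if $\eta_0<0$. The backward orbit from $m$ does not meet $x=0$ during $[\tau_1,t_0)$, since $\frac12|\xi_0|^2>K_{\tau_1}(t_0)$. By (i) it is disjoint from $WF(w)$ at times before $t_0$.

Let $z$ be the coordinate along $\xi_0$. Microlocally near $m$ we can factor $\cP_0=L\,(hD_z-\mathcal L(z))$. Here $L$ is elliptic, and $\mathcal L(z)$ acts in the other three variables and has a real principal symbol. The evolution in $z$ generated by $\mathcal L$ is uniformly bounded on $L^2$ and obeys Egorov's theorem \cite{Zw}. Take $Q_0$ microlocally equal to $1$ near $m$, with small microsupport inside the region where $\chi_rM=1$. Then
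$$(hD_z-\mathcal L)Q_0w=Q_0L^{-1}\chi_rMg+[hD_z-\mathcal L,Q_0]w+O(h^\infty).$$
The wave front set of the commutator term misses $m$ and its backward orbit. Compactly microlocalized operators are bounded on $L^1_zL^2$ and $L_z^\infty L^2$. So Duhamel's formula in $z$ gives, for $Q$ microsupported close enough to $m$,
$$\|Qw\|_{L^\infty_zL^2}\ls h^{-1}\|\chi_rMg\|_{L^1_zL^2}+O(h^\infty).$$
The same holds for $h\nabla Q$.

Cover the sphere of possible $\xi_0$ by finitely many such operators $Q_j$. If $M_1$ and $r_1$ are small enough, then $\chi_{r_1}M_1=\sum Q_j+R\,\cP_0+O(h^\infty)$. The elliptic parametrix $R$ has order $-2$ in $\xi$, and $R=R\chi_rM+O(h^\infty)$. Now \eqref{n1} and \eqref{n2} give \eqref{step}.

By \eqref{n1}, the term $V_hw$ contributes at most $Ch^{1/7}\|\chi_rMw\|_{B^*}$ to \eqref{step}. Iterate finitely many times with nested cutoffs, and bound the last remainder by \eqref{ell}.
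\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S3}
Call $\psi$ \emph{negligible} at a point if, for each $N$, it is $O(h^N)$ in some neighborhood of that point.

\begin{Lemma}\label{L1}
(i) At $x=0$ and $\eta\notin[0,K(t)]$, $\psi$ is negligible in $L^2_tH^1_x$.

(ii) At $x\ne0$ it is negligible, except on orbits that left the origin at some time $\sigma$ with energy at most $K(\sigma)$.

(iii) On a bounded time interval, the part of $\psi$ outside a bounded set of $(x,\eta)$ is $O(h^\infty)$ in $L^2_tH^1_x$.
\end{Lemma}

\begin{proof}
Subtract from $\psi$ the initial bound state times a smooth function of $t$, which equals $1$ for $t\le\tau_-$ and vanishes before the field starts. The subtracted term and the resulting source are concentrated at $x=0$, $\eta=0$. So Proposition \ref{P}(ii) gives (i). For (ii), use Proposition \ref{P}(i) and propagate (i) from the last passage through the origin.

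For (iii), put $x=\lambda x'$ and $\eta=\lambda^2\eta'$. The equation keeps its form, with $(h,\gamma,e)$ replaced by $(h/\lambda^2,\gamma/\lambda,e/\lambda)$. Thus (i) and (ii) hold uniformly in $\lambda\ge1$. For large $\lambda$ the exceptional points have $|x'|+|\eta'|^{1/2}\ls1/\lambda$. Hence $\psi=O((h/\lambda^2)^\infty)$ on $|x|+|\eta|^{1/2}\asymp\lambda$. Sum over dyadic $\lambda$.
\end{proof}

By Hardy's inequality, $\nabla V$ defines a bounded form on $H^1$. By Lemma \ref{L1}(iii), the spectrum of $\chi d$ is therefore bounded, up to $O(h^\infty)$ in $L^2$. It remains to consider scaled frequencies $\Omega$ in a compact subset of $[\eta_1,\infty)$.

Fix $N$ and a small $\delta>0$. Lemma \ref{L1} and a finite covering give $r>0$ with the following property. On $|x|\le r$ and near $\operatorname{supp}\chi$, $\psi$ agrees up to $O(h^N)$ with a function whose spectrum lies in $[-\delta,\max_{\operatorname{supp}\chi} K+\delta]$. So $\la\psi,\chi_r\nabla V\psi\ra$ contributes $O(h^{N-C})$ at frequencies $\Omega\ge\eta_1$.

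On the support of $(1-\chi_r)\nabla V$, $\psi$ is microlocalized in a compact part of the characteristic set. Multiplication by $e^{i\Omega t/h}$ shifts $\eta$, and so moves this set off itself. The remaining part of $d$ therefore contributes $O(h^\infty)$. This proves Theorem \ref{T1}(i).

Let $\theta\ne0$ be a smooth function of $t$, supported between the end of the field and $\tau_+$. There $\psi$ evolves under $H_0$. By the spectral theorem, the norm in Theorem \ref{T1}(ii) is bounded by a constant times the norm of the part of $\theta\psi$ with $\eta\ge\eta_1-\delta$. The orbits in Lemma \ref{L1}(ii) have final energy at most $K^{\rm el}$, and $K\le K^{\rm el}$. So this part is $O(h^\infty)$. \qed

\subsection{The adiabatic state}\label{S4}
We return to atomic units and to the setting of Theorem \ref{T2}. Put
$$a=\tfrac1{100},\qquad \ell=F^{-1/3},\qquad A(t)=e^{-1/(3|f(t)|)}.$$
We write $X\pq X'$ if $X\le C_\eps\om^{-\eps}X'$ for every $\eps>0$. Powers of $F$ and factors $e^{o(1/F)}$ are $\pq1$.

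For $\sigma$ in a small neighborhood $\Sigma$ of $\sigma_0$ there is a smooth return time $\tau(\sigma)$, with $\tau'\ne0$. We take $\Sigma$ so small that $K_{\tau_1}(\tau_0)<\frac12v_0^2$ for some $\tau_1<\inf\tau(\Sigma)$. Put $\tau(\sigma)=\infty$ for $\sigma\notin\Sigma$. By dominance and compactness there is $\eps_1>0$, with $e_0-2\eps_1>e_{\max}/2$, such that
\begin{equation}\label{beta}
|\beta(\sigma,\tau)|\gtrsim(\tau-\sigma)^2\min(1,|\tau-\tau(\sigma)|)\quad\text{if }|e(\sigma)|\ge e_0-2\eps_1,\ \ \sigma\le\tau\le\tau_0+\eps_1 .
\end{equation}
We consider only times with $\om t\le\tau_0+\eps_1$. Let $\vartheta(\tau)$ be smooth, equal to $1$ where $|e|\ge e_0-\eps_1$, and supported where $|e|>e_0-2\eps_1$.

Call a quantity \emph{small} if it is $O(\om^{-C}e^{-1/(3F(e_0-\eps_1))})$, with $C$ independent of $\nu$. Only finitely many such $C$ will occur. We choose $\nu_0$ so that all small quantities are $O(\om^{10}e^{-1/(3Fe_0)})$.

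Let $q$ be smooth, with $q(\zeta)=-\zeta$ for $\zeta\le-1$, $q=1$ for $\zeta\ge0$, and $q\ge\max(-\zeta,\frac12)$. Let $m$ be smooth, positive and nondecreasing, with $m(u)\ge u$, and $m(u)=u$ for $u\ge e_0-2\eps_1$. Put $f_\pm(t)=Fm(\pm e(\om t))$. For $\pm z\ge0$ define
$$Z=\pm\Big(\frac1{2f_\pm}-f_\pm^{-1/3}q(\zeta)\Big),\qquad\zeta=f_\pm^{1/3}\Big(|z|-\frac1{2f_\pm}\Big).$$
Then $Z$ is smooth and bounded, and $Z=z$ where $\zeta\le-1$. Set
$$U=-fZ,\qquad\tilde H=H_0+U,\qquad W=\tilde H-H=f(z-Z).$$
For $\pm z\ge0$ we have
\begin{equation}\label{U}
U+\tfrac12\ge\max\big(\tfrac12-f_\pm|z|,\ \tfrac12f_\pm^{2/3}\big).
\end{equation}

\begin{Lemma}\label{L2}
The lowest eigenvalue of $\tilde H(t)$ is $E=-\frac12+o(F)$. Its normalized eigenfunction $\f>0$ satisfies $\la x\ra^n(\f-\f_0)\to0$ in $H^2$ for all $n$.

Let $\Theta'=E$. For each $N$ there is $\tilde\f$ such that $\psi_b=e^{-i\Theta}\tilde\f$ equals $\psi$ before the pulse and solves $i\partial_t\psi_b=\tilde H\psi_b$ up to $O(\om^N)$ in $H^1$. Moreover:
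\begin{itemize}
\item $\|\partial_t^n\tilde\f\|_{H^2}\pq\om^n$, and $\tilde\f=O(\om^\infty)$ in the Schwartz topology on $|x|\ge F^{-2}$;
\item on $\pm z>0$, each Schwartz seminorm of $\partial_t^n(W\tilde\f)$ is $\pq\om^ne^{-1/(3f_\pm)}$.
\end{itemize}
The same bounds hold for $\tilde\f-\f$ with an extra factor $\om$.
\end{Lemma}

\begin{proof}
Use the IMS localization formula at radius $c/F$, with $c$ small. Inside, $U$ is a small perturbation of $H_0$. Outside, \eqref{U} applies and $|V|\ls F$. So $\tilde H$ has at most one eigenvalue, and no other spectrum, below $-\frac12+c'F^{2/3}$. Since $\|U\f_0\|\ls F$, this eigenvalue exists and $\|\f-\f_0\|\ls F^{1/3}$. Then $E+\frac12=\la\f_0,U\f\ra/\la\f_0,\f\ra=o(F)$ by parity.

Fix $\delta>0$. Outside a ball of fixed radius we have $|V|+|E+\frac12|\le\frac\delta2(U+\frac12)$. Let $\Phi$ be $1-\delta$ times the distance to that ball in the metric $(1+2U)dx^2$. Agmon's identity \cite{Ag} gives $\|(U+\frac12)^{1/2}e^\Phi\f\|\ls1$, and hence the weighted convergence of $\f$. It also gives
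\begin{equation}\label{ag}
\|e^\Phi u\|_{H^1}\ls F^{-C}\big(\|e^\Phi(\tilde H-E)u\|+\|u\|\big).
\end{equation}
By \eqref{U}, $\Phi\ge cF^{1/3}|x|-C$ everywhere. On the two components of $\operatorname{supp}W$ it also gives $\Phi\ge(1-2\delta)/(3f_\pm)$.

Put $\f^{(0)}=\f$ and solve $(\tilde H-E)\f^{(j+1)}=i\partial_t\f^{(j)}$ recursively. The component of $\f^{(j)}$ along $\f$ is fixed by the solvability condition $\la\f,\partial_t\f^{(j)}\ra=0$, with $\f^{(j)}=0$ before the pulse for $j\ge1$. We have $\|\partial_t^nU\|_\infty\pq\om^n$, and the inverse of the gap is $\pq1$. Induction with \eqref{ag} gives $\|e^\Phi\partial_t^n\f^{(j)}\|_{H^1}\pq\om^{n+j}$. Take $\tilde\f=\sum_{j\le N}\f^{(j)}$. The stated bounds follow by elliptic regularity, since $\delta$ is arbitrary.
\end{proof}

Take $N$ so large that $\om^N$ is small, and put $\psi_c=\psi-\psi_b$. Let $\rho(t)$ be the restriction of $W\tilde\f$ to the side $f(t)z>0$. Then
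\begin{equation}\label{psic}
(i\partial_t-H)\psi_c=-\vartheta(\om t)e^{-i\Theta}\rho+\text{small},\qquad
\|\psi_c\|_{H^1}\ls\om^{-C}e^{-1/(3Fe_{\max})}+\om^{N-C}.
\end{equation}
In particular $\la\psi_c,\nabla V\psi_c\ra$ is small. By reflection in $z$, we may assume $f>0$ on any one component of $\operatorname{supp}\vartheta$.

\subsection{The tunnelling amplitude}\label{S5}
Fix a time with $\om t\in\operatorname{supp}\vartheta$ and $f>0$. Put $z_f=1/(2f)$ and
$$\A(z)=\operatorname{Ai}\big((2f)^{1/3}(-E/f-z)\big),\qquad\text{so that}\quad-\tfrac12\A''-fz\A=E\A .$$

\begin{Lemma}\label{L3}
Uniformly in such times,
$$\Lambda:=\int_{z>0}\A\,W\f\,dx=(2f)^{1/6}\,\frac2f\,e^{-1/(3f)}(1+o(1)).$$
The measure $\mu=f^{2/3}(1+|\zeta|)\f\,dx$ on $\{z>0,\ \zeta\ge-5\}$ has mass $O(\Lambda)$. Its mass outside the ball $|x-z_fe_z|\le F^{-5/6}$ is $o(\Lambda)$.
\end{Lemma}

\begin{proof}
For $z>0$, let $I,J,I_2,J_2$ be the integrals over $x_\perp$ of $\f$, $\f/|x|$, $|x_\perp|^2\f$ and $|x_\perp|^2\f/|x|$. Then $0\le J\le I/z$ and
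$$\tfrac12I''=(U-E)I-J,\qquad\tfrac12I_2''=(U-E)I_2-J_2-2I .$$
By Lemma \ref{L2}, $I\to2\sqrt\pi(1+z)e^{-z}$ locally in $C^1$, and $I_2$ is locally bounded. Fix a large $z_0$. Put $\kappa=(1-2fz)_+^{1/2}$ and $z_1=z_f-f^{-1/3}$.

The function $y=-I'/I$ solves $y'=y^2-I''/I$, and $I''/I\asymp\kappa^2+f^{2/3}$ for $z\ge z_0$. Since $I$ is positive and decays, $y(z)$ lies between the infimum and the supremum of $(I''/I)^{1/2}$ on $[z,\infty)$. Thus
\begin{equation}\label{y}
f^{1/3}\ls y\ls\kappa+f^{1/3}.
\end{equation}
Away from $z_f$ we have $(y-\kappa)'=(y+\kappa)(y-\kappa)+O(1/z)$. Integrating backwards gives $y=\kappa+O_\delta(1/z)$ on $[z_0,(1-\delta)z_f]$.

Next let $n=I_2/I$. Since $1/|x|$ decreases with $|x_\perp|$, Chebyshev's inequality gives $IJ_2\le I_2J$. Hence $(I^2n')'\ge-4I^2$, and so
$$n'(z)\le4I(z)^{-2}\int_z^\infty I^2 .$$
It follows that $n\ls z$ for $z_0\le z\le z_f/2$, and $n\ls f^{-1/3}z$ for all $z\ge z_0$. Note also that $1/z-n/(2z^3)\le J/I\le1/z$.

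The Wronskian $w=\frac12(\A'I-\A I')$ satisfies $w'=\A(J-WI)$. Therefore
$$\Lambda=w(z_1)+\int_{z_1}^\infty\A J\,dz .$$
We have $w(z_1)\asymp f^{1/3}I(z_1)$. By \eqref{y} the last integral is $O(f^{2/3}I(z_1))$, so $\Lambda\sim w(z_1)$. The claims on $\mu$ follow from \eqref{y}, the bound $n\ls f^{-1/3}z$, and Markov's inequality.

On $[z_0,z_1]$ we have $W=0$, so
$$\frac{w'}w=\frac{2J/I}{\A'/\A+y}.$$
Here $\A'/\A\gtrsim\kappa$, and $\A'/\A=\kappa+O_\delta(f)$ for $z\le(1-\delta)z_f$. The right side is therefore $1/(z\kappa)+O(z^{-2})$ up to $z_f/2$. It is $(1+o(1))/(z\kappa)$ from there to $(1-\delta)z_f$, and $O(1/(z\kappa))$ throughout. Integration gives
$$\log\frac{w(z_1)}{w(z_0)}=\log\frac{4z_f}{z_0}+O(1/z_0)+O(\sqrt\delta)+o(1).$$
Since $E=-\frac12+o(f)$, the Airy asymptotics give $\A\sim(2f)^{1/6}e^{-1/(3f)}e^z/(2\sqrt\pi)$ for bounded $z$. So $w(z_0)\sim(2f)^{1/6}e^{-1/(3f)}(z_0+\frac12)$. Let $z_0\to\infty$ and $\delta\to0$.
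\end{proof}

\subsection{The flight of a packet}\label{S6}
Put $T=t-s$, $p=-i\nabla$, and
$$k(t,s)=\int_s^tf,\qquad b(t,s)=\int_s^tk(t',s)dt',\qquad S(t,s)=\tfrac12\int_s^tk(t',s)^2dt' .$$
The propagator for $V=0$ is
\begin{equation}\label{volkov}
U_0(t,s)g\,(x)=e^{i(kz-S)}(e^{iT\Delta/2}g)(x-be_z).
\end{equation}
Write $V_R=(1-\chi_R)V$. Let $V_\flat=V_{\delta/F}$, with $\delta$ small and fixed, and let $U_\flat$ be the propagator with $V$ replaced by $V_\flat$. For $\om s\in\operatorname{supp}\vartheta$ put
$$t_r=\tau(\om s)/\om,\qquad t_1=t_r-\om^{-a},\qquad t_2=t_r+\om^{-a}.$$
For $y\in\R^3$ define the norms $\|g\|_{N,y}=\sum_{|\alpha|+|\alpha'|\le N}\|((x-y)/\ell)^\alpha(\ell p)^{\alpha'}g\|$.

\begin{Lemma}\label{L4}
Let $f(s)>0$, $y_z\ge z_f/2$, $|y|\le2F^{-2}$, and $s\le t\le t_1$. Put
$$y(t)=y+b(t,s)e_z,\qquad u(t)=U_\flat(t,s)g,\qquad g(t)=U_0(t,s)^{-1}u(t).$$
For each $N$ there is $N'$ such that the following hold.

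(i) With $\theta_y=\int_s^tdt'/|y(t')|$, we have $\|g(t)-e^{i\theta_y}g\|_{N,y}\ls F^{1/6}\|g\|_{N',y}$.

(ii) If $T\ge\om^{-a}$, then $u(t)$ has $H^1$ norm $O(\om^N)\|g\|_{N',y}$ on $|x-y(t)|\ge|y(t)|/2$.

(iii) $\|g(t')-g(t)\|\pq(T^{-1}+\om)\|g\|_{N',y}$ for $t\le t'\le t_1$.
\end{Lemma}

\begin{proof}
Put $\lambda=\ell^2+T$, $X=x-y(t)$, $\Pi=p-k(t,s)e_z$ and $\eps(t)=\lambda/(\ell|y(t)|)$. By \eqref{beta},
$$|y(t)|\gtrsim F^{-1}+FT^2\min(1,\om(t_r-t)).$$
Since $F\log(1/\om)=\nu$, this gives
\begin{equation}\label{ints}
\int\frac{1+F^2\lambda}{|y(t)|}\,dt\ls1,\qquad\eps\ls F^{1/3},\qquad\eps\ls(F/\lambda)^{a/2}.
\end{equation}

Let $n_{\alpha\alpha'}=\|(\ell X/\lambda)^\alpha(\ell\Pi)^{\alpha'}u\|$. Let $S_N(t)$ be its supremum over $|\alpha|+|\alpha'|\le N$ and over $[s,t]$. The Heisenberg derivatives are $\dot X=\Pi$ and $\dot\Pi=-\nabla V_\flat$. For $j\ge1$,
$$\ell^j|\nabla^jV_\flat|\ls\frac{\ell F}{F^{-1}+|x|}\ls\frac{\ell F(1+F|X|)}{|y(t)|}.$$
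Consequently, for $|\alpha|+|\alpha'|\le N$,
$$\frac d{dt}\big(\lambda^{|\alpha|}n_{\alpha\alpha'}\big)\ls\lambda^{|\alpha|-1}\max_{|\tilde\alpha|<|\alpha|}n_{\tilde\alpha\tilde\alpha'}+\lambda^{|\alpha|}\frac{\ell F+F^2\lambda}{|y(t)|}S_N .$$
The maximum is over total order at most $N$, and that term is absent when $\alpha=0$. Integrate and use induction on $|\alpha|$. This gives
$$S_N(t)\ls S_N(s)+\int_s^t\frac{1+F^2\lambda}{|y(t')|}S_N\,dt' .$$
By \eqref{ints} and Gronwall's inequality, $S_N\ls\|g\|_{N,y}$.

On the set $|X|\ge|y(t)|/2$ we have $1\le2\eps|\ell X/\lambda|$. There we gain any power of $\eps$, and so any power of $F/\lambda$. This proves (ii). It also gives $\|V_\flat u\|\ls\|g\|_{N',y}/|y(t)|$, and (iii) follows.

The norm $\|g(t)\|_{N,y}$ is a sum of terms $\|\mathcal Zu\|$, where $\mathcal Z$ is a monomial in $(X-T\Pi)/\ell$ and $\ell\Pi$. These operators are conserved by $U_0$. The commutator $[\mathcal Z,V_\flat]$ is a sum of lower monomials with coefficients $O((\lambda/\ell)^j|\nabla^jV_\flat|)$, $j\ge1$. On $|X|\le|y(t)|/2$ these coefficients are $O(\eps/|y(t)|)$. The complementary set contributes an integrable term, by the gain just noted. Gronwall's inequality gives $\|g(t)\|_{N,y}\ls\|g\|_{N',y}$.

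The same splitting gives $\|(V_\flat(x)-V_\flat(y(t)))u\|\ls\eps|y(t)|^{-1}\|g\|_{N',y}$. Hence $\|g(t)-e^{i\theta_y}g\|\ls F^{1/3}\|g\|_{N',y}$. Interpolation with the bound of order $2N$ proves (i).
\end{proof}

We also need a cruder bound. Consider the Schr\"odinger evolution with a real potential $\mathcal V$, on a time interval of length $O(L_*/p_*)$. Suppose $L_*p_*\ge1$ and $\int\|\nabla^j\mathcal V\|_\infty dt\ls p_*^j$ for all $j\ge1$. Commutation and Gronwall's inequality show that, for any $y$,
\begin{equation}\label{M}
\sum_{|\alpha|+|\alpha'|\le N}\|((x-y)/L_*)^\alpha(p/p_*)^{\alpha'}u\|\quad\text{grows by at most a constant factor.}
\end{equation}

\begin{Lemma}\label{L5}
For $\om s\in\Sigma\cap\operatorname{supp}\vartheta$ with $\om t_1\le\tau_0+\eps_1$, let $g_s=U_0(t_1,s)^{-1}U_\flat(t_1,s)\rho(s)$. The Schwartz seminorms of $g_s$ are $\pq A(s)$. Those of $g_{s'}-g_s$ are $\pq\om^{1/10}A(s)$ when $|s'-s|\ls\om^{-a}$. Finally, $|\int\A g_s\,dx|=\Lambda(1+o(1))$, with $\A$ and $\Lambda$ taken at time $s$.
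\end{Lemma}

\begin{proof}
Use a smooth partition of unity on cubes of side comparable to $\ell$. Up to $O(\om^\infty)$, it writes $\rho(s)$ as a sum of $\pq1$ packets to which Lemma \ref{L4} applies. This gives the first claim.

By Lemma \ref{L4}(iii), replacing $t_1$ by $s+\om^{-1/5}$ changes $g_s$ by $\pq\om^{1/5}A$ in $L^2$. Over this shorter time, the fields seen from $s$ and from $s'$ differ by $O(\om^{1-a})$. By \eqref{M}, a factor $z$ costs at most $\om^{-2/5}$. Duhamel's formula and Lemma \ref{L2} give $\|g_{s'}-g_s\|\pq\om^{1/5}A$, and we interpolate.

For the last claim we may replace $\rho$ by $W\f$, with an error $\pq\om A$. Let $\rho_j$ be the pieces of $W\f$, with centers $y_j$. In units of $\ell$, the equation for $\f$ has smooth bounded coefficients on $\zeta\ge-5$. Interior elliptic estimates therefore bound $\ell^{3/2}\|\rho_j\|_{N,y_j}$ by the $\mu$-mass of a slightly larger cube. Since $\A$ is bounded and $\|g\|_{L^1}\ls\ell^{3/2}\|g\|_{2,y}$, Lemmas \ref{L3} and \ref{L4}(i) give
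$$\int\A g_s\,dx=\sum_je^{i\theta_{y_j}}\int\A\rho_j\,dx+O(F^{1/6}\Lambda).$$
Finally $|\nabla_y\theta_y|\le\int|y(t)|^{-2}dt\ls F$. So the phases agree up to $o(1)$ on the ball of Lemma \ref{L3}, which carries all but $o(\Lambda)$ of the mass.
\end{proof}

\subsection{The approximate solution}\label{S7}
Let $u_s(t)$, $t\ge s$, solve the Schr\"odinger equation with data $u_s(s)=e^{-i\Theta(s)}\rho(s)$ and with $V$ replaced by
$$V^{(s)}(t)=V_\flat\ \ (t\le t_1),\qquad V_{\om^a}\ \ (t_1<t\le t_2),\qquad V_{|b(t,s)|/2}\ \ (t>t_2).$$
Put $u(t)=i\int_{s<t}\vartheta(\om s)u_s(t)\,ds$. Then
\begin{equation}\label{res}
(i\partial_t-H)(\psi_c-u)=i\int_{s<t}\vartheta(\om s)(V-V^{(s)})u_s\,ds+\text{small}.
\end{equation}
We examine the integral at departure and at return. In between, for $\om^{-a}\le T$ and $t\le t_1$, the integrand is $O(\om^\infty)$ by Lemma \ref{L4}(ii).

\subsubsection{Departure}
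Insert in the definition of $u$ a smooth cutoff in $\om^aT$, equal to $1$ for $T\le\om^{-a}$ and to $0$ for $T\ge2\om^{-a}$. Call the result $e^{-i\Theta}\tilde u$.

\begin{Lemma}\label{L6}
We have $\|\partial_t^n\tilde u\|_{H^1}\pq\om^{n(1-3a)-a}e^{-1/(3Fe_{\max})}$. If $\delta$ is small enough, then $(V-V_\flat)\tilde u$ is small in $L^2(dt\,dx)$.
\end{Lemma}

\begin{proof}
Use $T$ as the integration variable. A $t$-derivative of $U_\flat(t,t-T)$ inserts a factor $f'z$ under an integral of length $T$. By \eqref{M} this costs $\om T^3$. The other factors vary more slowly. This proves the first claim.

By Lemma \ref{L4}(ii), on $fz\le\frac12-\delta$,
$$(-\tfrac12\Delta-fz+V_\flat-E-i\partial_t)\tilde u=O(\om^\infty).$$
Choose a smooth function $\Phi_0$ that is constant on $(-\infty,\delta e_{\max}]$ and vanishes on $[\frac12-2\delta,\infty)$. We can arrange $\Phi_0'(u)^2\le(1-\delta)(1-2u)_+$ and $\Phi_0(0)\ge\frac13-C\delta$. Put $\Phi=\Phi_0(fz)/f$ and $\tilde v=e^\Phi\theta(fz)\tilde u$, where $\theta$ falls from $1$ to $0$ on $[\frac12-2\delta,\frac12-\delta]$.

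On the support of $\tilde v$ we have $-fz+V_\flat-E-\frac12|\nabla\Phi|^2\ge\delta^2/2$. Agmon's identity, integrated in $t$, gives
$$\|\tilde v\|_{L^2H^1}^2\ls\|\tilde u\|_{L^2}^2+\|\partial_t\tilde v\|\,\|\tilde v\|+O(\om^\infty).$$
The terms containing $\partial_t(e^\Phi\theta)$ are imaginary and drop out. Since $e^\Phi$ is polynomially bounded, the first claim shows that
$$\|\partial_t\tilde v\|\le\om^{1/2}\|\tilde v\|+\om^{(1-n)/2}\|\partial_t^n\tilde v\|=\om^{1/2}\|\tilde v\|+O(\om^\infty).$$
This term can be absorbed. By Hardy's inequality, $\|(V-V_\flat)\tilde u\|\ls\om^{-C}e^{-(2/3-C\delta)/(Fe_{\max})}$. This is small because $e_0-\eps_1>e_{\max}/2$.
\end{proof}

\subsubsection{Return}
For $t\ge t_1$ write $u_s=e^{-i\Theta(s)}e^{i(kz-S)}G(t,x-be_z)$. Then
$$i\partial_tG=\big(-\tfrac12\Delta+V^{(s)}(t,y+be_z)\big)G,\qquad G(t_1)=G^0(t_1),\qquad G^0=e^{iT\Delta/2}g_s .$$
Here $T\asymp1/\om$. The explicit free kernel gives
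\begin{equation}\label{free}
G^0=(2\pi iT)^{-3/2}e^{i|y|^2/2T}\big(\hat g_s(y/T)+O(\om^{1-a}A(s))\big),\qquad
|\partial^\alpha G^0|\pq\om^{3/2}A(s)\la y/T\ra^{-n},
\end{equation}
for all $\alpha$ and $n$, where $\hat g(\xi)=\int e^{-i\xi\cdot x}g\,dx$.

\begin{Lemma}\label{L7}
(i) For $t\ge t_2$, $u_s=O(\om^\infty)$ in $H^1(|x|\le|b|/2)$.

(ii) For $t_1\le t\le t_2$ and $|\alpha|\le2$, $\|\partial^\alpha(G-G^0)\|_\infty\pq\om^{3/4}\,\om^{3/2}A(s)$.
\end{Lemma}

\begin{proof}
Apply \eqref{M} with $p_*=\om^{-3a}$ and $L_*=\om^{-1}+p_*(t-t_1)$. For $t\ge t_2$ we have $|b|\gtrsim P(t-t_r)$, so $L_*/|b|\pq\om^a$. This proves (i).

The same bound shows that $G$ and $G^0$ have momenta below $p_1=\om^{-4a}$, up to $O(\om^\infty)$. So $\partial^\alpha(G-G^0)(t_*,y_*)$ is the pairing of $G-G^0$ with a test function centered at $y_*$, of width $1/p_1$ and norm $O(p_1^{3/2+|\alpha|})$. Evolve this function backwards. By \eqref{M} it stays in the ball $|y-y_*|\le L_1=\om^{-6a}$, up to $O(\om^\infty)$. On that ball the potential has $L^2$ norm $O(L_1^{3/2}/(L_1+|y_*+be_z|))$. Duhamel's formula and \eqref{free} bound the pairing by
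$$p_1^{3/2+|\alpha|}L_1^{3/2}\,\om^{3/2}A(s)\int_{t_1}^{t_2}\frac{dt}{L_1+|y_*+b(t,s)e_z|},$$
in the sense of $\pq$. The integral is $\pq\om$, since $|\partial_tb|\asymp P$. Finally $1-23a>3/4$.
\end{proof}

We have shown that the right side of \eqref{res} is $\s$ plus a small term, where
$$\s=i\int_{t_1(s)<t\le t_2(s)}\vartheta(\om s)\,\chi_{\om^a}V\,u_s\,ds .$$
Accordingly,
\begin{equation}\label{dec}
\psi_c=u+w_1+w_2,\qquad(i\partial_t-H)w_1=\s,\qquad w_1=0\ \text{ for }\om t<\tau_1,
\end{equation}
and both $w_2$ and $(i\partial_t-H)w_2$ are small in $L^2(dt\,dx)$.

The times $s$ that contribute to $\s(t)$ satisfy $|s-s(t)|\ls\om^{-a}$. In that range $|b(t,s)|/T\asymp F|s-s(t)|$ and $A(s)\sim A(s(t))$. So \eqref{free} and Lemma \ref{L7}(ii) give
\begin{equation}\label{sbound}
|\s(t,x)|\pq\om^{3/2}A(s(t))\,|x|^{-1}\mathbf 1_{|x|\le\om^a}.
\end{equation}

\subsection{Proof of Theorem \ref{T2}}\label{S8}
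By symmetry $d$ points along the $z$ axis. Put $D=\la\psi_b,\partial_zV\psi_c\ra$. Then
$$d_z=\la\psi_b,\partial_zV\psi_b\ra+D+\bar D+\la\psi_c,\partial_zV\psi_c\ra .$$
Choose a cutoff $M$ at $(\tau_0,\frac12v_0^2)$. Take its time support so short that $A(s(t))$ varies on it by a factor of at most $\om^{-a/2}$, and let $A_*$ be the minimum of $A(s(t))$ there. Apply Proposition \ref{P}(ii) to $w_1$ with $N$ large; this is allowed by the choice of $\tau_1$. We obtain $M_1$ and $r$. Take $\bar\J\times\bar\I$ inside the region where $M_1=1$, with $0\notin\bar\I$ and with $\J$ short compared with $\I$.

The square root of the right side of \eqref{formula} is at least $\om^{2+o(1)}A_*$. We may therefore discard any term that contributes $O(\om^{2+a/4}A_*)$ to $\Y^{1/2}$.

\subsubsection{Terms that do not contribute}
The first term of $d_z$ is slowly varying, by Lemma \ref{L2}. The last is small, by \eqref{psic}. The frequencies of $\bar D$ in $P^2\I$ come from negative energies of $\psi$ near the nucleus, which are negligible by Lemma \ref{L1}(i).

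Since $\psi_b$ is localized and has scaled frequency zero, we may replace $\psi_c$ in $D$ by $\chi_rM_1\psi_c$, with $\chi_r$ in scaled variables. Now use \eqref{dec}. The term with $w_2$ is small, by \eqref{ell}.

In atomic units the shells $\Omega_j$ have radii $2^j/P$, $h\nabla$ becomes $\nabla/P$, and the factor $h^{-1}$ in Proposition \ref{P} becomes $P^{-1}$. By \eqref{sbound},
$$\|\chi_rM_1w_1\|_{B^*}\pq P^{-1}\cdot\om^{a}\cdot\om^{3/2}\cdot\om^{-1/2}\cdot\om^{-a/2}A_*\pq\om^{2+a/2}A_* .$$
The function $\tilde\f$ is bounded and $|\partial_zV|\le|x|^{-2}$. Hence each shell contributes at most $C\|w\|_{B^*}$ to $\|\la\psi_b,\partial_zVw\ra\|_{L^2(dt)}$; on the innermost shell we use Hardy's inequality. There are $\pq1$ shells, so $w_1$ can be discarded.

For the term with $u$ we remove the cutoffs again. The part coming from $\tilde u$ is slowly varying, by Lemma \ref{L6}. By Lemmas \ref{L4}(ii) and \ref{L7}(i), the only packets left are those with $t_1(s)<t\le t_2(s)$.

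\subsubsection{Recombination}
For $\phi\in H^2(\R^3)$ and $|k|\ge1$,
\begin{equation}\label{osc}
\int\frac z{|x|^3}e^{ikz}\phi(x)\,dx=\frac{4\pi i}k\phi(0)+O(|k|^{-3/2}\|\phi\|_{H^2}).
\end{equation}
Indeed, the left side is $(2\pi)^{-3}\int\hat\phi(\xi)\,4\pi i(k+\xi_z)|ke_z+\xi|^{-2}d\xi$. For $|\xi|\le|k|/2$ the multiplier is $4\pi i/k+O(|\xi|/k^2)$. The Cauchy--Schwarz inequality on this region and on its complement gives \eqref{osc}.

Apply \eqref{osc} with $\phi=\bar{\tilde\f}\,G(t,\cdot-be_z)$, and use \eqref{free} and Lemma \ref{L7}(ii). The remaining part of $D$ equals
\begin{equation}\label{D}
e^{i\Theta(t)}\,\overline{\tilde\f(t,0)}\,\frac{4\pi i}{k(t)}\,u^0(t)+O(\om^{3-2a}A(s(t))),\qquad
u^0(t)=i\int e^{-i\Theta(s)}\big(U_0(t,s)g_s\big)(0)\,ds .
\end{equation}
Here $\tilde\f(t,0)\to\pi^{-1/2}$. By \eqref{free}, the integral may be taken, up to $O(\om^\infty)$, either over $|s-s(t)|\ls\om^{-a}$ or over a fixed range of $\om s$ slightly larger than the set of birth phases for $\J$.

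With the second choice, $u^0$ is a superposition of the functions $\exp(-\frac i2\int_s^t|\xi+k(t',s)e_z|^2dt')$ with $|\xi|\le\om^{-a}$. Their frequencies lie well inside $P^2\I$, because $\J$ is short. By nonstationary phase, the spectrum of $\chi e^{i\Theta}u^0/k$ lies in $P^2\I$ up to $O(\om^\infty)$.

\subsubsection{The returning density}
Now make the first choice. Put $s_0=s(t)$, $f_0=f(s_0)$ and $T_0=t-s_0$, and assume $f_0>0$. Let $v=-b(t,s)/T$ be the launch velocity. By \eqref{volkov} and \eqref{free}, the integrand of $u^0$ has amplitude $\hat g_s(ve_z)$ and phase $\Psi(s)=b^2/2T-S-\Theta(s)$. Differentiation gives
$$\Psi'(s)=\tfrac12v^2-E(s),\qquad v=f_0(s-s_0)+O(\om^{1-2a}).$$
By Lemma \ref{L5} we may replace $g_s$ by $g_{s_0}$. Up to an error $O(\om^{3/2+1/20}A(s_0))$,
$$|u^0(t)|=\frac{(2\pi T_0)^{-3/2}}{f_0}\Big|\int e^{i(v^3/6-E(s_0)v)/f_0}\,\hat g_{s_0}(ve_z)\,dv\Big|
=\frac{2\pi(2f_0)^{1/3}}{(2\pi T_0)^{3/2}f_0}\Big|\int\A\,g_{s_0}\,dx\Big| .$$
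The last step is the integral representation of the Airy function. Lemmas \ref{L3} and \ref{L5} now give
$$|u^0(t)|^2=\frac{4e^{-2/(3f_0)}}{\pi f_0^3T_0^3}(1+o(1)),$$
uniformly for $\om t\in\J$. So \eqref{D} equals $4\sqrt\pi\,ie^{i\Theta}u^0/k$ up to a relative error $o(1)$, pointwise. Plancherel's theorem yields \eqref{formula}. \qed

\section{Appendix: proof of Corollary \ref{C}}
Put $c=-\E\cos\tau$, so that $e=c''$, and let $l=(\tau-\sigma)/2$. Then
$$v(\sigma,\tau)=c'(\tau)-\frac{c(\tau)-c(\sigma)}{2l}.$$
Suppose first that $\E\equiv1$. For fixed $l$, both $v$ and $v+c'(\tau)$ are sinusoids in $(\sigma+\tau)/2$. Their squared amplitudes are the expressions maximized in \eqref{const}.

(i) If $l\le1$, then $|v|\le l\max|e|\le1<v_*$. Let $l\ge1$ and let $\tau$ be in the flat part. Then $v$ is a convex combination, with weights $\E(\sigma)$ and $1-\E(\sigma)$, of its value for $\E\equiv1$ and of $\sin\tau+\cos\tau/(2l)$. The latter has modulus at most $\sqrt5/2<v_*$. So $K\le v_*^2/2$ on the flat part, and Theorem \ref{T1}(i) applies.

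(iii) We must bound $|v|+|c'(\tau)|=\max|v\pm c'(\tau)|$. For $l\le1$ it is at most $2+\|\E'\|_\infty$. For $l\ge1$ we have $|v-c'|\le1$. Apart from the term $-2\E'(\tau)\cos\tau$, the quantity $v+c'$ is linear in $(\E(\sigma),\E(\tau))\in[0,1]^2$. At the four vertices its modulus is at most $0$, $\frac12$, $\sqrt{17}/2$ and $w_*$, and the largest of these is $w_*$. Now apply Theorem \ref{T1}(ii).

(ii) On the flat part, $\beta(\sigma,\tau)=\cos\sigma-\cos\tau-(\tau-\sigma)\sin\sigma$. Orbits born in $(-\pi/2,0)$ do not return there. For $\sigma\in[0,\pi/2)$ the first return time decreases from $2\pi$ as $\sigma$ increases. The picture repeats with period $\pi$.

At a maximum of $|v|$, the condition $\partial_\sigma v=0$ says that the launch velocity vanishes. The maximum $v_*$ is attained at $\sigma_*\approx0.313$, $\tau_*\approx4.40$, and $\cos\sigma_*>0.95$. As $\sigma_0$ runs over $(0,\sigma_*]$, the return energy therefore takes every value in $(0,v_*^2/2]$.

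Each of these returns is dominant. Indeed, $|e|\le0.94<e_0$ before $-\pi/2$, and orbits born in $[-\sigma_0,\sigma_0)$ or after $\pi-\sigma_0$ in a field at least $e_0$ have not returned by time $\tau_0$. Theorem \ref{T2} gives a yield of at least $\om^{5+1/\nu}$ in a small window and band. Multiplication by a smooth window shifts frequencies by $o(P^2)$, up to $O(\om^\infty)$. So the lower bound passes to the larger window $\chi$ and the band $\I$.

Finally, an admissible envelope is obtained as follows. Let $\E$ rise very slowly from $0$ to $0.9$. Put $\E=1-0.1\cos^2\tau$ on $[-\pi,-\pi/2]$; there $|e|=|\cos\tau|(1.6-0.9\cos^2\tau)<0.83$. Keep $\E=1$ up to a zero of $\cos\tau$ beyond $3\pi$, descend symmetrically, and smooth the second derivative at the junctions. \qed

\end{document}
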